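\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\Lb}{\underline L}
\newcommand{\hY}{\widehat Y}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ee}{\mathfrak e}

\begin{document}
\title[Quasilinear perturbations of extremal Reissner--Nordstr\"om]{Quasilinear scalar perturbations of\\ extremal Reissner--Nordstr\"om spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
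We prove small-data global existence for quasilinear wave equations on extremal Reissner--Nordstr\"om backgrounds, with no symmetry imposed on the solution. We assume the classical null condition at infinity and a scaling condition at the event horizon; the timelike minimal surface equation is an example. We also find the leading late-time term of the solution, and of each of its transversal derivatives, along the horizon. The proof rests on an energy estimate whose growth rate does not depend on the number of derivatives.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Introduction}
Waves travelling along the horizon of an extremal black hole are not redshifted. On the extremal Reissner--Nordstr\"om spacetime (ERN) this causes the Aretakis instability: along the horizon, the first transversal derivative of a generic linear wave does not decay, and the higher ones grow. The Einstein--Maxwell equations are quasilinear, so a stability proof for ERN will have to cope with such derivatives in the principal part of the equations. We study this issue for the model problem
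\begin{equation}\label{nw}
\Box_g\psi=F(x,\psi,\partial\psi,\partial^2\psi),
\end{equation}
where $g$ is the ERN metric and $F$ is affine in $\partial^2\psi$. We show that small solutions are global, and we compute the exact rates of their horizon instability.

\subsection{Linear and nonlinear waves on sub-extremal black holes}
The sub-extremal theory relies on the redshift estimates and the $r^p$-weighted estimates of Dafermos and Rodnianski \cite{DR1,DR2}. Small-data global existence was proved by Luk \cite{Luk} for semilinear equations on slowly rotating Kerr, and by Lindblad and Tohaneanu \cite{LT} for quasilinear equations near Schwarzschild. Quasilinear equations in the full sub-extremal Kerr range were treated by Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT} and by Hintz \cite{Hi}. Thanks to the redshift, none of these works needs a condition on the nonlinearity at the horizon.

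\subsection{Related works on extremal black holes}
\subsubsection{Linear waves}
Decay and horizon instability on ERN are due to Aretakis \cite{Ar1}. Precise tails were proved by Angelopoulos, Aretakis and Gajic \cite{AAGlin}, following heuristic and numerical work such as \cite{LMRT}. The near-horizon self-similarity behind the rates is discussed in \cite{GZ}. For charged fields and for extremal Kerr--Newman see \cite{Ga,FGW}.

\subsubsection{Nonlinear waves}
Aretakis \cite{Ar2} showed that small solutions can blow up on the horizon unless the nonlinearity has some structure there. For $F=A(x,\psi)g^{-1}(d\psi,d\psi)$, global existence was proved by Angelopoulos \cite{An} in spherical symmetry and by Angelopoulos, Aretakis and Gajic \cite{AAG} in general. The latter paper is our starting point. It also shows that, on the horizon, $|\psi|\lesssim v^{-1+\delta}$, $\partial_r\psi$ is almost conserved, and $\partial_r^2\psi$ generically grows linearly. Angelopoulos and Unger \cite{AU} gave a simpler existence proof for semilinear systems, in much weaker norms. Angelopoulos and Kadar \cite{AK} constructed semilinear waves backwards from scattering data. In spherical symmetry, Angelopoulos, Kehle and Unger \cite{AKU} proved codimension-one stability of ERN for the Einstein--Maxwell--scalar field system. Outside symmetry we know of no earlier global existence theorem for a quasilinear equation on an extremal black hole.

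\subsection{The main theorems}
\subsubsection{Notation}
In ingoing coordinates,
\[
g=-D\,dv^2+2\,dv\,dr+r^2g_{\mathbb S^2},\qquad D=(1-M/r)^2,
\]
and the event horizon is $\mathcal H^+=\{r=M\}$. Let $T=\partial_v$ and $Y=\partial_r$. Let $\Omega_1,\Omega_2,\Omega_3$ be the rotations, so that $\Delta=\sum\Omega_i^2$ is the Laplacian of the unit sphere. For $r>M$ let $u=v-2r_*$, where $dr_*=D^{-1}dr$, and let $\widetilde Y$ be $\partial_r$ in the coordinates $(u,r,\omega)$. Set
\begin{gather*}
y=1-\frac{2M}r,\qquad m=\frac{1-y^2}2,\qquad b=-y(1+m),\\
\tau=\frac v{2M}-\int_{-1}^y\frac{1-b}{m^2}\,dy',\qquad w=m+\frac1\tau .
\end{gather*}
The integrand is smooth for $y<1$. The level sets of $\tau$ are spacelike; they cross the horizon at $y=-1$ and reach null infinity at $y=1$. We write $\partial_y$ for the coordinate vector field of $(\tau,y,\omega)$, and define
\[
\D=\{\tau\ge1,\ m\ge-\tfrac1{10}\tau^{-3/2}\},\qquad \mathcal M=\D\cap\{y<1\},\qquad \Sigma=\mathcal M\cap\{\tau=1\}.
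\]
Thus $\mathcal M$ consists of the exterior to the future of $\Sigma$, the horizon, and a thin layer of the black hole interior. Finally, $f_0$ denotes the spherical mean of a function $f$, and $f_{\ge1}=f-f_0$.

\subsubsection{Statement of the theorems}
Below, $\Pi$ denotes a product $\partial^{\gamma_1}\psi\cdots\partial^{\gamma_d}\psi$ with $d\ge2$, $|\gamma_1|\le2$, and $|\gamma_i|\le1$ for $i\ge2$. The letter $j$ denotes a non-negative integer.

\begin{definition}\label{def}
The nonlinearity $F$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(H)] For $M/2\le r\le3M$ it is a finite sum of terms $c(v,r,\omega,\psi,\partial\psi)(r-M)^j\,\Pi$, with $\partial\in\{T,Y,\Omega_i\}$, such that
\begin{equation}\label{weight}
j+d+n_T-n_Y\ge2 .
\end{equation}
Here $n_T$ and $n_Y$ count the derivatives $T$ and $Y$ in $\Pi$.
\item[(I)] For $r\ge2M$ it is a finite sum of terms $c(u,r^{-1},\omega,\psi,\partial\psi)\,r^{-j}\,\Pi$, with $\partial\in\{T,\widetilde Y,r^{-1}\Omega_i\}$, such that $j+d+n\ge3$. Here $n$ counts the derivatives in $\Pi$ other than $T$.
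\end{itemize}
Each coefficient $c$ is a smooth function of the displayed arguments, with all derivatives bounded for small $(\psi,\partial\psi)$. If $|\gamma_1|=2$, then $c$ is independent of $v$, respectively $u$.
\end{definition}

Condition (I) is the classical null condition; it does not restrict cubic terms. We call the left side of \eqref{weight} the \emph{weight} of the term. It is the decay rate in $v$ suggested by $\psi\sim v^{-1}$, $T\sim v^{-1}$, $Y\sim v$ and $r-M\sim v^{-1}$. The leading terms of $\Box_g\psi$ have weight $1$.

Write $\mathcal Q=g^{-1}(d\psi,d\psi)$. Since $g^{-1}=2TY+DY^2+r^{-2}\sum\Omega_i^2$, every term of $\mathcal Q$ and of $g^{-1}(d\psi,d\mathcal Q)$ has $n_Y\le n_T+j$. Hence the following are admissible:
\begin{itemize}
\item $A(x,\psi)\mathcal Q$ plus terms at least cubic in $(\psi,T\psi)$, as in \cite{AAG}, with coefficients as in Definition \ref{def};
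\item the equations $\nabla^\mu(p(\mathcal Q)\nabla_\mu\psi)=0$ with $p(0)\ne0$, which include the timelike minimal surface equation, $p=(1+\mathcal Q)^{-1/2}$;
\item the quadratic quasilinear terms $T\mathcal Q$ and $r^{-2}\psi\Delta\psi$;
\item after a cutoff to bounded $r$, the terms $Y\psi\,T^2\psi$, $\psi^3Y^2\psi$ and $T\psi\,(Y\psi)^k$ for every $k\ge1$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $F$ be admissible and let $\delta>0$. There are $N_0,\epsilon_0,C$ with the following property. Suppose that the data $(r\psi,rT\psi)|_\Sigma$ are smooth in $(y,\omega)$ up to $y=1$ and have $C^{N_0}$ norm at most $\epsilon\le\epsilon_0$. Then \eqref{nw} has a unique smooth solution on $\mathcal M$ with these data, and $\phi=r\psi$ satisfies
\begin{equation}\label{est:main}
|\phi|+|\Omega\phi|\le C\epsilon\,\tau^{-3/2+\delta}w^{-1/2},\qquad |T\phi|\le C\epsilon\,\tau^{-2+\delta},\qquad|\partial_y\phi|\le C\epsilon .
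\end{equation}
\end{theorem}

The theorem applies in particular to small, smooth, compactly supported data that do not vanish at the horizon. The next result describes the instability.

\begin{theorem}\label{thm:qual}
For the solution of Theorem \ref{thm:main}, the limit $H=\lim_{v\to\infty}Y(r\psi_0)|_{\mathcal H^+}$ exists. It differs from the initial value of $Y(r\psi_0)|_{\mathcal H^+}$ by at most $C\epsilon^2$. For $M\le r\le2M$,
\begin{equation}\label{profile}
\Big|r\psi+\frac{4M^4H}{v\,(2M^2+(r-M)v)}\Big|+|\Omega\psi|\le C\epsilon\,v^{-11/10}.
\end{equation}
Moreover, for every $k\ge0$,
\begin{equation}\label{tower}
Y^k\psi|_{\mathcal H^+}=(-1)^{k+1}\,k!\,\frac HM\Big(\frac v{2M^2}\Big)^{k-1}+O(v^{k-11/10}),
\end{equation}
where the constant in the error depends on $k$ and $\psi$.
\end{theorem}

Theorem \ref{thm:qual} is new for the semilinear equations of \cite{AAG} as well; there, precise asymptotics were left for future work. Both theorems fail for some terms of lower weight (Section \ref{sec:other}).

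\begin{remark}
We use many derivatives, and we ask that the data and coefficients be smooth in $1/r$ at infinity. For the equations it covers, \cite{AU} needs much less regularity than we do.
\end{remark}

\subsection{The main difficulties}
Three features of \eqref{nw} are absent from the semilinear problem.

First, $\mathcal H^+$ is in general no longer characteristic. For $\nabla^\mu(p(\mathcal Q)\nabla_\mu\psi)=0$ with $p'/p>0$, it is timelike for the effective metric wherever $T\psi\neq0$. The exterior problem is then not closed.

Second, commuting with $T$ and $\Omega_i$ produces top-order terms with two transversal derivatives. These must be estimated without a redshift, although $Y^k\psi$ grows like $v^{k-1}$.

Third, decay estimates lose derivatives at the photon sphere $r=2M$, while the equation leaves no derivative to spare.

\subsection{Overview and method of proof}
We pass to a conformal picture in which the horizon and null infinity play identical roles, by the Couch--Torrence symmetry \cite{CT}. We then run a bootstrap argument with the following ingredients.

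\smallskip
1.\ \textbf{(A receding boundary)} The lateral boundary of $\D$ lies at distance $\simeq\tau^{-3/2}$ behind the horizon. This is far enough for it to stay spacelike for the effective metric. It is also close enough that interpolation carries exterior estimates into the layer.

\smallskip
2.\ \textbf{(Growth at a rate independent of the order)} We show that $N$ derivatives $T,\Omega_i,w\partial_y$ of the solution grow at most like a fixed power of $\tau$, whatever $N$ is. The weight $w$ gives the commutator with $\partial_y$ a good sign; see \eqref{redshift}. This takes the place of the redshift commutation of \cite{DR1}. A layer of width $v^{-1}$, a similar rescaled frame, and weighted $T$-energy estimates appear in the backward problem of \cite{AK}. There the number of commutations is limited by the decay rate.

\smallskip
3.\ \textbf{(Decay with loss of derivatives)} By item 2 and interpolation, any fixed loss of derivatives costs only an arbitrarily small power of $\tau$. Decay can therefore be proved on the exact background. This interplay of high and low norms goes back to the Nash--Moser method \cite{Kl}; see also \cite{DHRT,Hi}. Our linear estimates adapt the angular decomposition and the weighted hierarchies of \cite{AAGlin,AAG}.

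\smallskip
4.\ \textbf{(Commutation with $\tau T$)} Applying the same linear estimate to $\tau T\phi$ gives the extra decay of time derivatives that item 2 needs. This resembles the use of the scaling field in \cite{MTT}.

\smallskip
5.\ \textbf{(Characteristics)} As in \cite{An,AAG}, we bound $Y\phi_0$ by a transport equation. The same equation yields Theorem \ref{thm:qual}.

\section{Energy inequalities}\label{sec:energy}

\subsection{The conformal wave operator}
By scaling we take $2M=1$, so that $T=\partial_\tau$ and $y=1-1/r$. A prime denotes $d/dy$. Integrals and divergences refer to $d\tau\,dy\,d\omega$. With $a=4-y^2$ we have $m'=-y$, $b'=-3m$ and $1-b^2=am^2$. The conformal inverse metric is
\[
G_0=r^2g^{-1}=-a\,T\otimes T+b\,(T\otimes\partial_y+\partial_y\otimes T)+m^2\partial_y\otimes\partial_y+\textstyle\sum\Omega_i\otimes\Omega_i ,
\]
and $P\phi:=r^3\Box_g(r^{-1}\phi)=\dv(G_0d\phi)-m\phi$ is given by
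\begin{equation}\label{P}
P\phi=-aT^2\phi+2bT\partial_y\phi+b'T\phi+\partial_y(m^2\partial_y\phi)+\Delta\phi-m\phi .
\end{equation}
This operator is smooth on $\D$ and invariant under the reflection $y\mapsto-y$. Every estimate near $y=-1$ therefore has a mirror image near $y=1$. Put
\[
R=m^2\partial_y+bT,\quad L=T+R,\quad\Lb=T-R,\quad\nu=\frac{1-b}{m^2},\quad\hY=r^2Y=\partial_y-\nu T,\quad\rho=1+y .
\]
Then $\nu$ is smooth and positive for $y<1$, and
\begin{equation}\label{Pnull}
m^2P=-L\Lb+m^2(\Delta-m),\qquad P=2T\hY+\hY m^2\hY+\Delta-m .
\end{equation}
Let $\Gamma^I$ denote products of $T$ and the $\Omega_i$. These commute with $P$. Define
\[
|f|_n=\sum_{k+|I|\le n}w^k|\partial_y^k\Gamma^If|,\qquad z=\frac1{\tau w}.
\]
On $\D$ we have $m\ge-\frac1{10}$, $w\simeq|m|+\tau^{-1}$, $0<z\le\frac{10}9$ and $m/w=1-z$.

In this section and in Section \ref{sec:decay}, $\phi$ is any smooth function on $[1,\tau_1]\times[-1,1]\times\mathbb S^2$, and $S=P\phi$. We write $\Sigma_\tau$ for the time slices of this region. Constants never depend on $\tau_1$. For a parameter $0<\eta<1$ define
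\begin{gather*}
E_n(\tau)=\sum_{|I|\le n}\int_{\Sigma_\tau}m^{2-\eta}(\partial_y\Gamma^I\phi)^2+\sum_{|I|\le n+1}\int_{\Sigma_\tau}(\Gamma^I\phi)^2,\\
B_n(\tau)=\sum_{|I|\le n}\int_{\Sigma_\tau}\big(m^{3-\eta}(\partial_y\Gamma^I\phi)^2+m^{1-\eta}(\Gamma^I\phi)^2\big),\\
\F_\sigma=\sup_{\Sigma_1}|\phi|_{22}^2+\int_1^{\tau_1}\!\!\int_{\Sigma_\tau}\tau^\sigma w\,|S|_{20}^2 .
\end{gather*}

\subsection{A Morawetz estimate}
Estimates of the following type are known \cite{Ar1,AAG}; see \cite{HMV} for short proofs of the local part. We prove the version that we need. The third multiplier below is a ghost weight, as in \cite{Al,AAG}.

\begin{proposition}\label{prop:mor}
For $n\le15$, $s\ge0$ and $s+\eta\le\sigma$,
\[
\sup_\tau\tau^sE_n+\int_1^{\tau_1}\tau^sB_n\,d\tau\lesssim\F_\sigma+s\int_1^{\tau_1}\tau^{s-1}E_n\,d\tau .
\]
\end{proposition}

\begin{proof}
By commutation it suffices to treat $n=0$, using only $|S|_1$. All identities are understood after integration over $\mathbb S^2$. Let $U=|\Omega\phi|^2+m\phi^2$. For a function $f(y)$, \eqref{Pnull} gives
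\begin{equation}\label{idL}
\begin{split}
-2SfL\phi={}&T\big[f\nu(L\phi)^2+f(1+b)U\big]+\partial_y\big[f(m^2U-(L\phi)^2)\big]\\
&+f'(L\phi)^2-(fm^2)'|\Omega\phi|^2-(fm^3)'\phi^2 .
\end{split}
\end{equation}
We combine three identities.

(i) Add \eqref{idL} with $f=1$ to its mirror image. The bulk terms cancel. The density under $T$ is $2\ee_T$, where $\ee_T=a(T\phi)^2+m^2(\partial_y\phi)^2+U$. Each of $y=\pm1$ contributes the favourable flux $4(T\phi)^2$.

(ii) Using $Ry=m^2$ and $R^3y=6y^2m^4-2m^5$, we find
\[
-S\big(yR\phi+\tfrac12m^2\phi\big)=T\ee+\partial_y\mathfrak j+(R\phi)^2+y^2m|\Omega\phi|^2+\tfrac12m^3\phi^2,
\]
where
\begin{align*}
\ee&=\frac y{4m^2}\big[(1-b)(L\phi)^2-(1+b)(\Lb\phi)^2\big]+\tfrac12m^2\phi\,(aT\phi-b\partial_y\phi)+\tfrac12by|\Omega\phi|^2,\\
\mathfrak j&=-\tfrac12y\big[(T\phi)^2+(R\phi)^2-m^2|\Omega\phi|^2\big]-\tfrac12m^2\phi R\phi .
\end{align*}
Here $|\ee|\lesssim\ee_T$, and $|\mathfrak j|=(T\phi)^2$ at $y=\pm1$.

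(iii) Add \eqref{idL} with $f=\big(\frac{1+y^3}{1-y^3}\big)^\eta$ to its mirror image, in which $f$ becomes $1/f$. There are no boundary terms, because $L\phi=O(m^2)$ at $y=1$ and $\Lb\phi=O(m^2)$ at $y=-1$. The density is non-negative, and its sum with $\ee_T$ is comparable to $m^{2-\eta}(\partial_y\phi)^2+(T\phi)^2+U$. We have $f'/f\simeq y^2/m$. The coefficients of $|\Omega\phi|^2$ and $\phi^2$ in the bulk are $-((f-1/f)m^2)'$ and $-((f-1/f)m^3)'$. They are positive near $y=\pm1$ and $O(y^2)$ elsewhere.

Add to (iii) a large multiple of (ii) and a still larger multiple of (i). The total bulk is bounded below by a multiple of
\[
\mathcal B=y^2m^{-1}\big(f(L\phi)^2+f^{-1}(\Lb\phi)^2\big)+(R\phi)^2+m^3\phi^2 .
\]
Since $m^2\partial_y=R-bT=L-(1+b)T=(1-b)T-\Lb$ and $|b|\lesssim|y|$, we get
\[
\mathcal B\gtrsim m^{3-\eta}(\partial_y\phi)^2+y^2m^{\eta-1}\big((T\phi)^2+(R\phi)^2\big)+m^3\phi^2 .
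\]
By Hardy's inequality \eqref{hardy}, $\int\mathcal B\gtrsim B_0$, and the integral of the total density is comparable to $E_0$.

The total multiplier has the form $\chi(y)T\phi+O\big((m^{1-\eta}\mathcal B)^{1/2}\big)$, with $\chi$ smooth and supported in $|y|\le\frac12$. Write $\chi ST\phi=T(\chi S\phi)-\chi\phi\,TS$. Add $\int\chi S\phi$ and a large multiple of $\int_{|y|\le1/2}S^2$ to the energy. We obtain $\widetilde E\simeq E_0+\int_{|y|\le1/2}S^2$ with
\[
\frac d{d\tau}\widetilde E+cB_0\le C\int_{\Sigma_\tau}m^{1-\eta}|S|_1^2\le C\tau^\eta\int_{\Sigma_\tau}w|S|_1^2 .
\]
Multiply by $\tau^s$ and integrate.
\end{proof}

\subsection{Weighted estimates at the horizon and at infinity}
Let $\xi_0=\hY\phi_0$ and $\xi_1=\hY^2\phi_{\ge1}$.

\begin{proposition}\label{prop:rp}
Let $k\in\{0,1\}$, $p>0$, and $s=0$ or $s\ge1$. Assume that $p+s<\min(\sigma,3+k)$, and put $q=2+2k-p$. For $|I|\le n\le13$,
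\[
\sup_\tau\tau^s\!\int_{\Sigma_\tau\cap\{\rho\le1\}}\!\rho^q(\Gamma^I\xi_k)^2+\int_1^{\tau_1}\!\!\int_{\Sigma_\tau\cap\{\rho\le1\}}\!\tau^s\rho^{q+1}(\Gamma^I\xi_k)^2\lesssim\F_\sigma+\int_1^{\tau_1}\tau^sB_{n+2}\,d\tau .
\]
\end{proposition}

\begin{proof}
After commuting and projecting, we may assume that $n=0$, that $\phi=\phi_0$ if $k=0$, and that $\phi=\phi_{\ge1}$ if $k=1$. Put $\varphi=\hY^k\phi$ and $\xi=\hY\varphi$. As $m^2=\rho^2+O(\rho^3)$, \eqref{Pnull} gives
\[
2T\xi+m^2\hY\xi+(k+1)(m^2)'\xi+(\Delta+2k)\varphi=\hY^kS+O(\rho|\varphi|+k|\phi|).
\]
Let $V=|\Omega\varphi|^2-2k\varphi^2$. It vanishes if $k=0$. If $k=1$ its integral over $\mathbb S^2$ is non-negative, by Poincar\'e's inequality.

Let $W=\chi\rho^q$, where $\chi\ge0$ is a cutoff equal to $1$ for $\rho\le1$ and to $0$ for $\rho\ge\frac32$. Multiplying by $2W\xi$ turns the left side into
\[
T\ee_p+\partial_y\big[W(m^2\xi^2-V)\big]+\big[2(k+1)(m^2)'W-(m^2W)'\big]\xi^2+W'V,
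\]
where $\ee_p=W((1+b)\xi^2+\nu V)$. The coefficient of $\xi^2$ is $(2k+p+O(\rho))\rho^{q+1}$. There is no boundary term at $\rho=0$, since $q>-1$, and $q>0$ if $k=1$.

Put $\mathrm{Loc}=B_2+\int_{\Sigma_\tau}wS^2$. By \eqref{P}, it controls all derivatives of $\phi$ up to order two on compact subsets of $\{|y|<1\}$. Applying \eqref{hardy} $k+1$ times, with $\partial_y=\hY+\nu T$, gives
\[
\int\chi\rho^{q-1}(\rho^2\varphi^2+k\phi^2)\lesssim\int_{\rho\le1}\rho^{q+3}\xi^2+\mathrm{Loc}.
\]
Indeed, the terms coming from $\nu T$ are $\rho^{5-p}(T\phi)^2$ and, if $k=1$, $\rho^{7-p}(T\hY\phi)^2$; both are controlled by $B_2$ since $p<4$. The integral on the right is absorbed by the bulk for small $\rho$, and is bounded by $\mathrm{Loc}$ elsewhere. Hence
\begin{equation}\label{rpdiff}
\frac d{d\tau}\int\ee_p+c\int\rho\,\ee_p\le C\,\mathrm{Loc}+C\int W|\xi\,\hY^kS| .
\end{equation}

If $s\ge1$, Young's inequality gives $s\tau^{s-1}\ee_p\le\frac c2\tau^s\rho\,\ee_p+C\rho\,\ee_{p+s}$. We therefore add $\tau^s$ times \eqref{rpdiff} to a large multiple of \eqref{rpdiff} with $p+s$ in place of $p$.

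It remains to treat the source. Let $\beta=\sigma-p-s>0$, and use
\[
|\xi\,\hY^kS|\le\lambda\tau^{-\beta}w\,\xi^2+\lambda^{-1}\tau^\beta w^{-1}(\hY^kS)^2
\]
with $\lambda$ small. As $\tau^{-\beta}w\le\rho+\tau^{-1-\beta}$, the first term is handled by the bulk and by Gr\"onwall's inequality. By \eqref{sing}, the second contributes at most a multiple of
\[
\int\tau^\beta\big(\tau^sw^{1-p}+w^{1-p-s}\big)|S|_2^2\lesssim\int\tau^\sigma w|S|_2^2 .\qedhere
\]
\end{proof}

\section{Bootstrap assumptions}\label{sec:boot}
From now on $\partial\in\{T,\partial_y,\Omega_i\}$ and $J=(\phi,\partial\phi)$. The number of derivatives $\partial_y$ in a product is denoted by $n_y$.

\begin{lemma}\label{lem:N}
For $\phi=r\psi$, equation \eqref{nw} reads $P\phi=\N$, where $\N$ is a finite sum of terms
\begin{equation}\label{term}
c(\tau,y,\omega,J)\,m^j\,\partial^{\gamma_1}\phi\cdots\partial^{\gamma_d}\phi,\qquad j+d+\min(n_T,1)-n_y\ge2 .
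\end{equation}
Here $d\ge2$, $|\gamma_1|\le2$, and $|\gamma_i|\le1$ for $i\ge2$. The coefficients are defined on all of $\D$, have bounded derivatives for small $J$, and do not depend on $\tau$ if $|\gamma_1|=2$. Near $y=1$ we have $j\ge n_y$.
\end{lemma}

\begin{proof}
Use a partition of unity in $r$. In the region of (H), $r-M$ is a smooth multiple of $m$, and $Y=r^{-2}(\partial_y-\nu T)$. Substituting $\psi=\phi/r$ either turns a derivative $Y$ into $\partial_y$, turns it into $T$, or deletes it. So $j+d+n_T-n_y\ge2$.

In the region of (I), $1/r=1-y$ is a smooth multiple of $m$, and $\widetilde Y=r^{-2}(\partial_y+m^{-2}(1+b)T)$. A factor with $n$ derivatives other than $T$ is thus a smooth combination of terms $m^{1+n+n_y}\partial^\gamma\phi$. After multiplication by $r^3$, condition (I) gives $j\ge n_y$, and again $j+d+n_T-n_y\ge2$. We extend the coefficients across $y=1$ by Seeley's extension operator \cite{Se}.

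Finally, $n_T+n_y\le d+1$. So if $n_T\ge2$ then $d+1-n_y\ge2$, which gives \eqref{term}.
\end{proof}

We extend the data across $y=1$ in the same way, and solve $P\phi=\N$ on $\D$. Introduce the frame $e=(e_0,e_1,\Omega_1,\Omega_2,\Omega_3)$ and the vector $\Theta$ by
\[
e_0=w^{-1}T,\qquad e_1=w\partial_y,\qquad\Theta=w^{-1}(\phi,e\phi).
\]
We have $e_0\log w=-z^2$ and $e_1\log w=-y$. The commutators of the frame fields are bounded combinations of frame fields.

Let $\wt\gamma=1+\min(n_T,1)-n_y$ for a single factor, and write $\partial^\gamma\phi=w^{\wt\gamma}\Psi_\gamma$. If $|\gamma|\le1$, then $\Psi_\gamma$ is a component of $\Theta$. If $|\gamma|=2$, then $|\Psi_\gamma|_n\lesssim|\Theta|_{n+1}$. Each term \eqref{term} therefore equals
\begin{equation}\label{normal}
w^2\,\mathcal C\,\Psi_{\gamma_1},\qquad\mathcal C=(m/w)^jw^i\,c\,\Psi_{\gamma_2}\cdots\Psi_{\gamma_d},\qquad i\ge0 .
\end{equation}

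Let $d_0$ be the largest degree $d$ that occurs. We may assume that $\delta\le(100(d_0+30))^{-1}$. Let $\phi$ be a smooth solution on $\D_{\tau_1}=\D\cap\{\tau\le\tau_1\}$, where $\tau_1\ge2$. The bootstrap assumptions are:
\begin{gather}
|\Theta|_1\le\epsilon^{1/2}\tau^\delta z^{3/2},\tag{\textbf{A1}}\label{A1}\\
|\partial_y\phi|\le\epsilon^{1/2},\tag{\textbf{A2}}\label{A2}\\
|T^2\phi|\le\epsilon^{1/2}\tau^{-9/4}.\tag{\textbf{A3}}\label{A3}
\end{gather}
They imply $|J|\lesssim\epsilon^{1/2}$.

Let $h^{\alpha\beta}\partial_\alpha\partial_\beta\phi$ be the second-order part of $\N$. We may take $h$ symmetric, since $[\Omega_i,\Omega_j]\phi$ has the same weight as $\Omega_i\Omega_j\phi$. The effective inverse metric is $G=G_0-h$. Let $\hat h$ denote the components of $h$ in the frame $e$.

\begin{lemma}\label{lem:h}
Under \eqref{A1}--\eqref{A3},
\[
|h(d\tau,d\tau)|\lesssim\epsilon^{1/2},\qquad|\hat h|\lesssim\epsilon^{1/2}\tau^{-7/8},\qquad|\hat h|+|e\hat h|\lesssim\epsilon^{1/2}\tau^{-1/8}z .
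\]
\end{lemma}

\begin{proof}
The first bound holds because $h^{\alpha\beta}=O(|J|)$. By \eqref{normal}, $\hat h$ is a sum of terms $w\,\mathcal C$ and $w^2\mathcal C$, and $|\mathcal C|_1\lesssim\epsilon^{1/2}\tau^{d_0\delta}z^{3/2}$. Since $wz^{3/2}\lesssim\min(\tau^{-1},\tau^{-1/2}z)$, this proves everything except the bound for $e_0\hat h$. For that, note that
\[
|T\Theta|\lesssim w|\Theta|_1+w^{-2}|T^2\phi|\lesssim\epsilon^{1/2}\tau^{-1/4}z .
\]
As $c$ is independent of $\tau$ and $|T\log w|\lesssim\tau^{-1}$, we get $|e_0\hat h|\lesssim\tau^{d_0\delta}(|T\Theta|+\tau^{-1}|\Theta|)$.
\end{proof}

\section{Decay and boundedness estimates}\label{sec:decay}
We return to the linear setting of Section \ref{sec:energy}.

\begin{proposition}\label{prop:decay}
If $2<s<\sigma\le3$, then
\[
\sup\,\tau^sw\phi^2+\int_1^{\tau_1}\!\!\int_{\Sigma_\tau}\tau^sw\phi^2\lesssim\F_\sigma .
\]
\end{proposition}

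\begin{proof}
Choose $\eta$ with $s+\eta<\sigma$. By \eqref{hardy} and $\partial_y=\hY+\nu T$,
\[
E_n\lesssim B_{n+3}+\sum_{|I|\le n+1}\sum_{k=0,1}\int_{\rho\le1}\rho^{2+2k-\eta}(\Gamma^I\xi_k)^2+(\text{mirror terms}).
\]
Let $s'\in\{1,2,s\}$. Apply Proposition \ref{prop:rp} with $p=1+\eta$ and time weight $\tau^{s'-1}$, and then Proposition \ref{prop:mor}. This gives
\[
\sup\tau^{s'}E_n+\int\big(\tau^{s'}B_n+\tau^{s'-1}E_n\big)d\tau\lesssim\F_\sigma+\int\tau^{s'-1}B_{n+3}\,d\tau .
\]
Proposition \ref{prop:mor} with $s=0$ gives $\int B_{12}\,d\tau\lesssim\F_\sigma$. Now take $(s',n)=(1,9)$, $(2,6)$ and $(s,3)$ in turn. We obtain
\[
\sup\tau^sE_3+\int(\tau^sB_3+\tau^{s-1}E_3)\,d\tau\lesssim\F_\sigma ,
\]
which contains the integrated estimate.

For the pointwise estimate let $f=\Omega^I\phi$ with $|I|\le2$. By \eqref{sob} on intervals of length $\simeq w$ and Sobolev's inequality on $\mathbb S^2$, it suffices to show that $\int_{\Sigma_\tau}(f^2+w^2(\partial_yf)^2)\lesssim\tau^{-s}\F_\sigma$. The energy $E_3$ controls everything except the derivative term in $\{\rho\le1/\tau\}$ and its mirror image. There, \eqref{hardy} with $\rho_1=1/\tau$ gives
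\[
\tau^{-2}\int_{\rho\le1/\tau}(\partial_yf)^2\lesssim E_3+\sum_{k=0,1}\int_{\rho\le1/\tau}\tau^{-2}\rho^{2k}(\Omega^I\xi_k)^2 .
\]
On this set $\tau^{-2}\rho^{2k}\le\tau^{-s}\rho^{2+2k-s}$. Proposition \ref{prop:rp} with $p=s$ and no time weight finishes the proof.
\end{proof}

\begin{proposition}\label{prop:holder}
For $0<\rho_1\le1$ and all $\tau,\omega$, we have $\int_0^{\rho_1}|\hY^2\phi_{\ge1}|\,d\rho\lesssim\rho_1^{9/20}\F_4^{1/2}$.
\end{proposition}

\begin{proof}
Propositions \ref{prop:mor} and \ref{prop:rp}, with $s=0$, $k=1$ and $p=\frac{39}{10}$, give $\int_{\rho\le1}\rho^{1/10}(\Omega^I\xi_1)^2\lesssim\F_4$ for $|I|\le2$. Apply the Sobolev and Cauchy--Schwarz inequalities.
\end{proof}

\section{Growth estimates}\label{sec:growth}

\subsection{Growth of high derivatives}
We use the cells $Q$ of Appendix \ref{app:cells}. These have unit length in $\tau$ and length $\simeq w$ in $y$, and norms on them are taken after rescaling to unit size.

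\begin{proposition}\label{prop:growth}
There is an absolute constant $A_0$, and for each $N\ge4$ a constant $c_N>0$, with the following property. Assume \eqref{A1}--\eqref{A3}, with $\epsilon$ small independently of $N$. If $1\le\tau_a\le\tau_1-1$ and $\kappa:=\epsilon^{1/2}\tau_a^{-1/8}\le c_N$, then
\[
\int_{\D\cap\{\tau_a\le\tau\le\tau_1\}}\tau^{-2A_0}w^2|\Theta|_N^2\le C(N,\tau_a)\,\mathsf d^2,\qquad\mathsf d:=\sup_{\D\cap\{\tau=\tau_a\}}|\phi|_{N+1}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: timelike directions.} In the frame $(e_0,e_1)$, the radial parts of $G_0$ and of its inverse are
\[
\begin{pmatrix}-aw^2&b\\b&(1-z)^2\end{pmatrix},\qquad\begin{pmatrix}-(1-z)^2&b\\b&aw^2\end{pmatrix}.
\]
Both have determinant $-1$. Their entries, and the frame derivatives of these, are bounded. Set
\[
X=T+\frac y{10\tau}e_1,\qquad\widehat X=w^{-1}X=e_0+\frac{zy}{10}e_1,\qquad\theta=\tau+\frac1w,\qquad\zeta=m+\frac{\tau^{-3/2}}{10}.
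\]
Note that $\theta\simeq\tau$, and that $w\,d\theta$ has frame components $(1+z^2,y)$. Using $by=-y^2(1+m)$, we find
\[
G_0^{-1}(\widehat X,\widehat X)\le-(1-z)^2-\tfrac1{10}zy^2,\qquad G_0(w\,d\theta,w\,d\theta)\le-aw^2-\tfrac45y^2 .
\]
Both right sides are at most $-c<0$, because $w\simeq1-z\simeq1$ for $|y|\le\frac12$. Also $G_0(d\tau,d\tau)=-a$. On the lateral boundary $\{\zeta=0\}$ we have $G_0(d\zeta,d\zeta)\le-\frac14\tau^{-5/2}$ and $|e\zeta|\lesssim\tau^{-1}$.

By Lemma \ref{lem:h}, $\widehat X$ and $w\,d\theta$ are uniformly timelike for $G$ as well. By the same lemma $d\tau$ is timelike for $G$, and so is $d\zeta$ on the lateral boundary. Moreover $X\tau$, $X\theta$ and $-X\zeta$ are positive.

\smallskip
\emph{Step 2: the energy identity.} For a function $\varphi$, let $\mathcal P\varphi=P\varphi-h^{\alpha\beta}\partial_\alpha\partial_\beta\varphi$ and
\[
\mathbf J=(X\varphi)\,G\,d\varphi-\tfrac12\big(G(d\varphi,d\varphi)+w\varphi^2\big)X .
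\]
By Step 1 and the dominant energy property, $-\mathbf J(d\theta)\gtrsim|e\varphi|^2+w\varphi^2$. For the same reason, the outward fluxes of $\mathbf J$ through $\{\tau=\tau_1\}$ and $\{\zeta=0\}$ are non-positive. We compute
\begin{align*}
\dv\mathbf J={}&\big(\mathcal P\varphi-(\partial_\alpha h^{\alpha\beta})\partial_\beta\varphi-\tau^{-1}\varphi\big)X\varphi-\tfrac12(\mathcal L_XG)(d\varphi,d\varphi)\\
&-\tfrac12(Xw)\varphi^2-\tfrac12(\dv X)\big(G(d\varphi,d\varphi)+w\varphi^2\big).
\end{align*}
We have $\mathcal L_TG_0=0$, and the frame components of $X-T$ are $O(\tau^{-1})$ together with their frame derivatives. Also $|X\varphi|\lesssim w|e\varphi|$, and $w(|\hat h|+|e\hat h|)\lesssim\epsilon^{1/2}\tau^{-1}$ by Lemma \ref{lem:h}. Hence
\[
\dv\mathbf J\ge(\mathcal P\varphi)X\varphi-C\tau^{-1}(|e\varphi|^2+w\varphi^2)
\]
with $C$ absolute. We can thus fix an absolute $A_0$ such that, for all $\alpha\ge2A_0-1$,
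\begin{equation}\label{basic}
\theta^\alpha\dv(\theta^{-\alpha}\mathbf J)\ge(\mathcal P\varphi)X\varphi+\tau^{-1}\big(|e\varphi|^2+w\varphi^2\big).
\end{equation}

In the rest of the proof, constants may depend on $N$, and those multiplying $\mathsf d$ also on $\tau_a$. Let $\|f\|^2=\int\tau^{-2A_0}f^2$, the integral being over $\D\cap\{\tau_a\le\tau\le\tau_1\}$. Define
\begin{gather*}
\Lambda_k=\sum_{i\le k}\sum_{|I|\le N-i}w^i\big(|\partial_y^i\Gamma^I\phi|+|e\,\partial_y^i\Gamma^I\phi|\big),\\
\mathcal R_{k,I}=w^k\big(\partial_y^k\Gamma^I\N-h^{\alpha\beta}\partial_\alpha\partial_\beta\partial_y^k\Gamma^I\phi\big),\qquad
\mathcal S=|\N|_{N-1}+\sum_{k+|I|\le N}|\mathcal R_{k,I}| .
\end{gather*}
Note that $\Lambda_N\simeq w|\Theta|_N$.

\smallskip
\emph{Step 3: Killing commutators.} Take $\varphi=\Gamma^I\phi$, so that $\mathcal P\varphi=\mathcal R_{0,I}$. Integrate \eqref{basic} with $\alpha=2A_0-1$. On each slice, \eqref{hardy} gives $\int\varphi^2\lesssim\int(|e\varphi|^2+w\varphi^2)$. Hence
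\begin{equation}\label{k0}
\|\Lambda_0\|\lesssim\mathsf d+\|\tau w\,\mathcal S\| .
\end{equation}

\smallskip
\emph{Step 4: transversal commutators.} Let $\varphi=\partial_y^k\Gamma^I\phi$ with $k\ge1$ and $k+|I|\le N$. Put $\Xi=w^{-k}(\Lambda_{k-1}+\mathcal S)$ and $\ell=b\,e_0\varphi+\frac12(1-z)^2e_1\varphi$. We claim that
\begin{equation}\label{known}
|\varphi|+|T\varphi|+|\Omega\varphi|+|\ell|\lesssim\Xi,\qquad\mathcal P\varphi=2ky(1-z)\,e_1\varphi+O(\Xi).
\end{equation}

The first three bounds hold because each of these functions is $w^{-1}e_1$ applied to a derivative of $\phi$ of order at most $N$ with only $k-1$ factors $\partial_y$.

For $\ell$, note that $2w\ell=2bT\varphi+m^2\partial_y\varphi$, and apply $\partial_y^{k-1}\Gamma^I$ to $P\phi=\N$. By \eqref{P}, $2w\ell-\partial_y^{k-1}\Gamma^I\N$ is a bounded combination of $m\varphi$ and of terms $\partial_y^i\Gamma^{I'}\phi$ with $i\le k-1$ and $|I'|\le|I|+2$. All of these are $O(w^{1-k}\Lambda_{k-1})$.

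Finally, \eqref{P} shows that $[\partial_y^k,P]\Gamma^I\phi$ equals $k(m^2)'\partial_y\varphi$ plus a bounded combination of $\varphi$, $T\varphi$ and the same terms $\partial_y^i\Gamma^{I'}\phi$. Since $(m^2)'\partial_y=-2y(1-z)e_1$, this proves \eqref{known}.

Now \eqref{basic} with $\alpha=2A_0$ gives
\[
\dv\big(w^{2k-1}\theta^{-2A_0}\mathbf J\big)\ge w^{2k}\theta^{-2A_0}\mathcal K,\qquad\mathcal K=(\mathcal P\varphi)\widehat X\varphi+(2k-1)\,w^{-1}\mathbf J(d\log w).
\]
We show that $\mathcal K\ge c|e\varphi|^2-C\Xi^2$. For $|y|\le\frac12$ this is immediate: there $w\simeq1-z\simeq1$, so \eqref{known} gives $|e\varphi|\lesssim\Xi$.

Let $|y|\ge\frac12$. By \eqref{known} and $b=-y(1+m)$, we have $e_0\varphi=\frac{(1-z)^2}{2y(1+m)}e_1\varphi+O(\Xi)$. Therefore
\begin{align*}
y\widehat X\varphi&=\mu\,e_1\varphi+O(\Xi),\qquad\mu:=\frac{(1-z)^2}{2(1+m)}+\frac{zy^2}{10}\gtrsim1,\\
G_0(d\varphi,d\log w)&=y\big[(1+m)z^2-\tfrac12(1-z)^2\big]e_1\varphi+O(\Xi),\\
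G_0(d\varphi,d\varphi)&=-a(T\varphi)^2+2\ell\,e_1\varphi+|\Omega\varphi|^2=O(\Xi|e\varphi|).
\end{align*}
Up to an error $O(\Xi|e\varphi|+\Xi^2+\kappa|e\varphi|^2)$, it follows that $\mathcal K$ equals $\mu(e_1\varphi)^2$ times
\begin{equation}\label{redshift}
\begin{split}
&2k(1-z)+(2k-1)\big[(1+m)z^2-\tfrac12(1-z)^2\big]\\
&\qquad=(1-z)+(2k-1)\big[\tfrac12+(\tfrac12+m)z^2\big]\ \ge\ \tfrac12-\tfrac19 .
\end{split}
\end{equation}
As $|e\varphi|\lesssim|e_1\varphi|+\Xi$, the lower bound for $\mathcal K$ follows if $c_N$ is small. Integrating, we get $\|\Lambda_k\|\lesssim\mathsf d+\|\Lambda_{k-1}\|+\|\mathcal S\|$. Induction on $k$, starting from \eqref{k0}, gives
\begin{equation}\label{kN}
\|\Lambda_N\|\lesssim\mathsf d+\|\tau w\,\mathcal S\| .
\end{equation}

\smallskip
\emph{Step 5: the nonlinear terms.} Fix a cell $Q$ and a term \eqref{normal}. Put $\beta=\epsilon^{1/2}\tau^\delta z^{3/2}$. By \eqref{A1}, the bound $|J|\lesssim\epsilon^{1/2}$, and \eqref{moser1}, we have on $Q$
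\begin{align*}
\|\mathcal C\|_{C^1}&\lesssim\tau^{(d_0-1)\delta}\beta,&\|\mathcal C\|_{H^N}&\lesssim\tau^{(d_0-1)\delta}\|\Theta\|_{H^N},\\
\|\Psi_{\gamma_1}\|_{C^0}&\lesssim\beta,&\|\Psi_{\gamma_1}\|_{H^{N-1}}&\lesssim\|\Theta\|_{H^N}.
\end{align*}
For the second bound we also used $\|\Theta\|_{C^0}\lesssim\|\Theta\|_{H^N}$.

If $|\gamma_1|\le1$, then $\|\Psi_{\gamma_1}\|_{H^N}\lesssim\|\Theta\|_{H^N}$, and we apply \eqref{moser1} to the whole term. If $|\gamma_1|=2$, the term contributes two commutators to $\mathcal R_{k,I}$. The first is that of $\partial_y^k\Gamma^I$ with the coefficient of $\partial^{\gamma_1}\phi$, to which \eqref{moser2} applies. The second is that of $\Gamma^I$ with $\partial^{\gamma_1}$. It involves only commutators of rotations, so it lowers the order and keeps $n_T$ and $n_y$. In all cases
\[
\|\mathcal S\|_{L^2(Q)}\lesssim\epsilon^{1/2}\tau^{d_0\delta}w^2z^{3/2}\|\Theta\|_{H^N(Q)} .
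\]
Since $\tau w^2z^{3/2}\lesssim\tau^{-1/2}$, summing over cells gives $\|\tau w\,\mathcal S\|\lesssim\kappa\|\Lambda_N\|$. This is absorbed in \eqref{kN} if $c_N$ is small.
\end{proof}

\subsection{An interpolation estimate}
\begin{lemma}\label{lem:interp}
Given $n$ and $0<\eta<\frac14$, there is $N$ such that, for every cell $Q$ and every smooth $f$,
\[
\|f\|_{C^n(Q)}\lesssim\tau^\eta\|f\|_{L^2(Q\cap\{|y|\le1\})}+\tau^{-A_0-12}\|f\|_{H^N(Q)} .
\]
\end{lemma}

\begin{proof}
By Sobolev's inequality and interpolation, for $\lambda\ge1$,
\[
\|f\|_{C^n}\lesssim\|f\|_{H^{n+3}}\lesssim\lambda\|f\|_{L^2}+\lambda^{-(N-n-3)/(n+3)}\|f\|_{H^N}.
\]
Take $\lambda=\tau^\eta$ and $N$ large. The part of $Q$ in $\{|y|>1\}$ has relative measure $O(\tau^{-1/2})$, so it contributes $O(\tau^{\eta-1/4})\|f\|_{C^0}$. For large $\tau$ this is absorbed. For bounded $\tau$ the lemma is Sobolev's inequality.
\end{proof}

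\section{The bootstrap argument}\label{sec:close}
Fix $\eta=\delta/(100(d_0+30))$. Let $N\geq 33$ be given by Lemma \ref{lem:interp} with $n=30$, and set $N_0=N+1$. Using the equation to compute higher time derivatives, we get $|\phi|_{N+1}\lesssim\epsilon$ at $\tau=1$.

\begin{theorem}\label{thm:close}
If $\epsilon$ is small and \eqref{A1}--\eqref{A3} hold on $\D_{\tau_1}$, then they hold with $C\epsilon$ in place of $\epsilon^{1/2}$. The constant $C$ is independent of $\epsilon$ and $\tau_1$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:growth} with $\tau_a=1$ gives $\|\Theta\|_{H^N(Q)}\lesssim\epsilon\tau^{A_0+2}$ on each cell. Let $f$ be $\phi$, $T\phi$, $\partial_y\phi_{\ge1}$ or a component of $\Theta$. Then Lemma \ref{lem:interp} gives
\begin{equation}\label{up}
\|f\|_{C^{30}(Q)}\lesssim\tau^\eta\|f\|_{L^2(Q\cap\{|y|\le1\})}+\epsilon\tau^{-10}.
\end{equation}
So a weighted pointwise or $L^2$ bound for $f$ in $\{|y|\le1\}$ gives the same bound for $|f|_{30}$ on $\D_{\tau_1}$, with a loss of $\tau^\eta$.

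\smallskip
\emph{Step 1: decay of $\phi$.} By \eqref{A1} and \eqref{up},
\begin{equation}\label{Theta}
|\Theta|_{30}\lesssim\epsilon^{1/2}\tau^{\delta+\eta}z^{3/2}.
\end{equation}
Then \eqref{normal} and the chain rule give $|\N|_{29}\lesssim\epsilon\tau^{1/50}w^2z^3=\epsilon\tau^{-3+1/50}w^{-1}$. As $\int w^{-1}dy\lesssim1+\log\tau$, we get $\F_4\lesssim\epsilon^2$ for $S=\N$. Proposition \ref{prop:decay} with $\sigma=3$ and $s=3-2\eta$, followed by \eqref{up}, yields
\begin{equation}\label{phi}
|\phi|_{30}\lesssim\epsilon\tau^{-3/2+2\eta}w^{-1/2},\qquad\int_{\D_{\tau_1}}\tau^{3-4\eta}w|\phi|_{30}^2\lesssim\epsilon^2 .
\end{equation}

\smallskip
\emph{Step 2: an improved bound for $\N$.} The first estimate in \eqref{phi} says that $w^{-1}|\phi|_{30}\lesssim\epsilon\tau^{2\eta}z^{3/2}$. In \eqref{term}, estimate one factor containing $T$, if there is one, by \eqref{Theta}. Estimate the other factors and the arguments of $c$ by \eqref{phi}. The total power of $w$ is $j+d+\min(n_T,1)-n_y\ge2$. Hence
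\begin{equation}\label{Nbound}
|\N|_{28}\lesssim\epsilon\tau^{\delta+\eta+2(d_0+28)\eta}w^2z^3\lesssim\epsilon\tau^{-3+5\delta/4}w^{-1}.
\end{equation}

\smallskip
\emph{Step 3: commutation with $\tau T$.} We have $P(\tau f)=\tau Pf+(2b\partial_y+b'-2aT)f$. Take $f=T\phi$, and use \eqref{P} to eliminate $(2b\partial_y+b')T\phi$. This gives
\[
P(\tau T\phi)=\tau T\N+\N-aT^2\phi-\partial_y(m^2\partial_y\phi)-\Delta\phi+m\phi .
\]
So $|P(\tau T\phi)|_{20}\lesssim\tau|\N|_{21}+|\phi|_{22}$. By \eqref{phi} and \eqref{Nbound}, the quantity $\F_\sigma$ of $\tau T\phi$ is $O(\epsilon^2)$ for $\sigma=3-\frac{11}4\delta$. Proposition \ref{prop:decay} with $s=\sigma-\eta$ and \eqref{up} give
\begin{equation}\label{Tphi}
|T\phi|_{30}\lesssim\epsilon\tau^{-5/2+3\delta/2}w^{-1/2}.
\end{equation}

\smallskip
\emph{Step 4: recovery of \eqref{A1} and \eqref{A3}.} Every smooth $f$ satisfies $|\partial_yTf|\lesssim|f|_2+|Pf|$. For $|y|\ge\frac12$ this follows from \eqref{P}, and for $|y|\le\frac12$ from $w\simeq1$.

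With $f=T\phi$ we get $|\partial_yT^2\phi|\lesssim\epsilon\tau^{-5/2+3\delta/2}w^{-1/2}$. Integrating from $y=0$ gives $|T^2\phi|\lesssim\epsilon\tau^{-5/2+3\delta/2}$, which improves \eqref{A3}.

With $f=\phi$ we get $|\partial_yT\phi|\lesssim\epsilon\tau^{-3/2+2\eta}w^{-1/2}$. Let $w_1=\tau^{-1+3\delta/2}$. Where $w\ge w_1$, \eqref{Tphi} gives $|T\phi|\lesssim\epsilon\tau^{-2+3\delta/4}$. Where $w<w_1$ we integrate in $y$ from $\{w=w_1\}$, which adds $O(\epsilon\tau^{-3/2+2\eta}w_1^{1/2})=O(\epsilon\tau^{-2+3\delta/4+2\eta})$. By \eqref{up},
\begin{equation}\label{Tphi2}
|T\phi|_{30}\lesssim\epsilon\tau^{-2+\delta}.
\end{equation}
Thus $|\Theta|_1\lesssim w^{-1}|\phi|_2+w^{-2}|T\phi|_1\lesssim\epsilon\tau^\delta z^{3/2}$, which improves \eqref{A1}.

\smallskip
\emph{Step 5: recovery of \eqref{A2}.} By symmetry we may take $y\le0$. By \eqref{Tphi2}, we may replace $\partial_y\phi$ by $\hY\phi$.

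For $\rho\ge\rho_1:=\tau^{-3/4}$, \eqref{phi} gives $|\hY\phi_{\ge1}|\lesssim\epsilon\tau^{-3/8+2\eta}$. For $0\le\rho\le\rho_1$ we integrate $\partial_y\hY\phi_{\ge1}=\hY^2\phi_{\ge1}+\nu T\hY\phi_{\ge1}$ from $\rho_1$. Proposition \ref{prop:holder} and \eqref{Tphi2} give $|\hY\phi_{\ge1}|\lesssim\epsilon\tau^{-27/80}$. By \eqref{up},
\begin{equation}\label{Y1}
|\partial_y\phi_{\ge1}|\lesssim\epsilon\tau^{-1/3}\qquad\text{on }\D_{\tau_1}.
\end{equation}

For $\xi=\hY\phi_0$, \eqref{Pnull} gives the transport equation
\begin{equation}\label{transport}
L\xi+(m^2)'\xi=m\phi_0+\N_0,\qquad L=(1+b)T+m^2\partial_y .
\end{equation}
We have $L\zeta<0$ on the lateral boundary. So the backward integral curves of $L$ stay in $\D\cap\{y\le0\}$ until $\tau=1$. Along such a curve,
\begin{equation}\label{duhamel}
\xi(\tau)=K(1)\xi(1)+\int_1^\tau K(\tau')\frac{m\phi_0+\N_0}{1+b}\,d\tau',\qquad K(\tau')=\exp\Big(-\int_{\tau'}^\tau\frac{(m^2)'}{1+b}\Big).
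\end{equation}
Here $1+b\ge1$ and $(m^2)'=-2ym\ge-C\tau^{-3/2}$, so $K\lesssim1$. By \eqref{phi} and \eqref{Nbound}, $|m\phi_0|+|\N_0|\lesssim\epsilon\tau^{-3/2+2\eta}$. Hence $|\xi|\lesssim\epsilon$. Together with \eqref{Y1}, this improves \eqref{A2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the classical local theory for quasilinear wave equations \cite[Section 6.4]{Ho}, localised by finite speed of propagation. It applies on a domain with compact spacelike slices and spacelike future lateral boundary. Smooth data then give a unique smooth local solution. This solution continues as long as its $C^2$ norm stays bounded and the slices and the boundary stay uniformly spacelike.

For small $\epsilon$ we obtain a solution on $\D_2$ with $C^2$ norm $O(\epsilon)$, so \eqref{A1}--\eqref{A3} hold there. On bounded time intervals these assumptions imply the continuation criterion, by Step 1 of Proposition \ref{prop:growth}. Theorem \ref{thm:close} and a continuity argument give a smooth solution on $\D$. The bounds \eqref{est:main} follow from \eqref{phi}, \eqref{Tphi2} and Step 5.

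It remains to prove uniqueness on $\mathcal M$, which also shows that the extensions across $y=1$ play no role. Since $j\ge n_y$ near $y=1$, we have $G(dy,dy)=O(m^2)$ and $G(dy,d\tau)=-1+O(m)$ there. For fixed $\tau_1$ and small $\lambda>0$, the covector $dy+\lambda\tau_1^{-1}d\tau$ therefore has norm $-2\lambda/\tau_1+O(\lambda^2)<0$ on $\{1-y=\lambda(1+\tau/\tau_1)\}$. It is also positive on $X$. Local uniqueness thus applies on the compact sets $\D_{\tau_1}\cap\{1-y\ge\lambda(1+\tau/\tau_1)\}$, and these exhaust $\mathcal M$.
\end{proof}

\section{Asymptotic instabilities on the horizon}
\begin{proof}[Proof of Theorem \ref{thm:qual}]
Now that \eqref{A1} holds with $C\epsilon$, the proof of \eqref{Nbound} gives $|\N|_1\lesssim\epsilon^2\tau^{-3+2\delta}w^{-1}$. On the horizon, \eqref{transport} reads $2T\xi=\N_0$. So the limit
\[
\widehat H=\lim_{\tau\to\infty}\xi|_{\rho=0}=\xi|_{\tau=1,\rho=0}+\frac12\int_1^\infty\N_0|_{\rho=0}\,d\tau
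\]
exists, and the integral is $O(\epsilon^2)$. Since $\hY=r^2Y$ and $M=\frac12$, we have $H=4\widehat H$.

We claim that, for $0\le\rho\le1$,
\begin{equation}\label{xi}
\xi=\widehat H\,(1+\rho\tau/2)^{-2}+O(\epsilon\,w\,\tau^{2\delta}).
\end{equation}
As $|\xi|\lesssim\epsilon$, we may assume that $\rho$ is small, and by continuity that it is positive. On the backward integral curve of $L$ through the given point, the radial coordinate is at most $\rho$. Along it, $K(\tau')=m(\tau')^2/m(\tau)^2$ and $\frac d{d\tau'}m^{-1}=\frac y{1+b}=-\frac12+O(\rho)$. Therefore
\[
K(\tau')=\big(1+\tfrac12\rho(\tau-\tau')(1+O(\rho))\big)^{-2}=(1+\rho\tau/2)^{-2}+O(\rho\tau').
\]
Moreover $\xi(1)=\xi|_{\tau=1,\rho=0}+O(\epsilon\rho)$. By \eqref{phi} and the bound for $|\N|_1$,
\[
\frac{m\phi_0+\N_0}{1+b}=\tfrac12\N_0|_{\rho=0}+O\big(\epsilon\rho\,(\tau')^{-1+2\delta}\big),\qquad\N_0|_{\rho=0}=O\big(\epsilon(\tau')^{-2+2\delta}\big).
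\]
Inserting these in \eqref{duhamel} proves \eqref{xi}.

Let $\phi_*=-2\widehat H\tau^{-1}(1+\rho\tau/2)^{-1}$, so that $\partial_y\phi_*=\widehat H(1+\rho\tau/2)^{-2}$. For $\rho\ge\tau^{-3/5}$, both $\phi_0$ and $\phi_*$ are $O(\epsilon\tau^{-6/5+2\delta})$, by \eqref{phi}. Integrating \eqref{xi} inwards from $\rho=\tau^{-3/5}$, and using \eqref{Tphi2}, gives $|\phi_0-\phi_*|\lesssim\epsilon\tau^{-6/5+2\delta}$ for $0\le\rho\le1$.

In the same way, \eqref{phi} for $\rho\ge\tau^{-7/9}$ and \eqref{Y1} for $\rho\le\tau^{-7/9}$ give $|\phi_{\ge1}|\lesssim\epsilon\tau^{-10/9+2\eta}$. Hence $|\phi-\phi_*|\lesssim\epsilon\tau^{-10/9+2\eta}$ for $0\le\rho\le1$.

We now apply Lemma \ref{lem:interp} to $\phi-\phi_*$ on the cells in $\{y\le0\}$, where $|\phi_*|_n\lesssim\epsilon$ for all $n$. We obtain
\begin{equation}\label{all}
|\phi-\phi_*|_n\le C_n\tau^{-11/10},
\end{equation}
with $C_n\lesssim\epsilon$ for $n\le30$. In fact \eqref{all} holds for every $n$. Indeed, whatever $N$ the lemma requires, Proposition \ref{prop:growth} applies once $\tau_a$ is large, and $A_0$ does not depend on $N$.

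We have $\tau=v+O(\rho)$ and $\rho=4(r-M)(1+O(\rho))$. So $\phi_*$ differs from the profile in \eqref{profile} by $O(\epsilon\tau^{-2})$, and \eqref{profile} follows. On the horizon $\tau=v$ and $w=1/v$, so that
\[
Y^k\psi=M^{-2k-1}\partial_y^k\phi+O(v^{k-2}),\qquad\partial_y^k\phi_*=(-1)^{k+1}k!\,\widehat H\,(v/2)^{k-1}.
\]
With \eqref{all}, this is \eqref{tower} for $M=\frac12$. The general case follows by scaling.
\end{proof}

\section{Remarks on other nonlinearities}\label{sec:other}
The bound $2$ in \eqref{weight} cannot be lowered in general. For any smooth solution of \eqref{nw}, the function $\xi=Y(r\psi_0)$ satisfies $2T\xi=MF_0$ on $\mathcal H^+$. Let $\chi(r)$ be a cutoff equal to $1$ near $r=M$.

\smallskip
\emph{Weight $1$.} Let $F=\chi\,\psi\,Y\psi$. If \eqref{tower} held for $k=0,1$ with $H\ne0$, then we would have $2T\xi=-2MH^2v^{-1}+O(v^{-11/10})$, and $\xi$ would have no limit. So Theorem \ref{thm:qual} fails for this equation.

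\smallskip
\emph{Weight $0$.} Let $F=\chi\,(Y(r\psi))^2$. Then $2T\xi\ge M\xi^2$, so no global smooth solution exists if $\xi$ is initially positive. This is the mechanism of \cite{Ar2}, and it shows that Theorem \ref{thm:main} fails here.

\smallskip
We do not decide which terms of weight $1$ allow global existence. In particular, the term $\Omega_i\psi\,Y\psi$ discussed in \cite{AU} is not covered. On the other hand, our proofs apply componentwise to systems in which the second-order terms act on each unknown through the same scalar operator $h^{\alpha\beta}\partial_\alpha\partial_\beta$.

\appendix
\section{}
\subsection{Basic inequalities}
For $\alpha>-1$, Hardy's inequality reads
\begin{equation}\label{hardy}
\int_0^{\rho_1}\rho^\alpha f^2\,d\rho\lesssim\int_0^{\rho_1}\rho^{\alpha+2}(f')^2\,d\rho+\int_{\rho_1/2}^{\rho_1}\rho^\alpha f^2\,d\rho ,
\end{equation}
with a constant independent of $\rho_1$. On an interval of length $l$,
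\begin{equation}\label{sob}
l\sup f^2\lesssim\int\big(f^2+l^2(f')^2\big).
\end{equation}
Use \eqref{sob} on $\{\rho\le1/\tau\}$, and $\rho\simeq w$ elsewhere. For $q>-1$ this gives
\begin{equation}\label{sing}
\int_0^{3/2}\rho^qw^{-1}f^2\,d\rho\lesssim\int_0^{3/2}w^{q-1}\big(f^2+w^2(f')^2\big)\,d\rho .
\end{equation}

\subsection{Cells}\label{app:cells}
Let $\tilde y=y\,(1+\frac15\tau^{-3/2})^{-1/2}$. Then $\D=\{\tau\ge1,\ |\tilde y|\le1\}$ and $w\simeq1-|\tilde y|+\tau^{-1}$. Over a unit interval in $\tau$, divide each of $\{-1\le\tilde y\le0\}$ and $\{0\le\tilde y\le1\}$ dyadically in $1-|\tilde y|$, stopping at a scale $\simeq1/\tau$. The product of the time interval, one of these pieces, and $\mathbb S^2$ is a \emph{cell}. A slab of $\D$ of duration at least $1$ is covered, with bounded overlap, by cells contained in it.

On a cell $Q$, each of $\tau$ and $w$ is comparable to a constant, and the $\tilde y$-interval has length $\simeq w$. We rescale this interval to unit length, and take the norms $C^n(Q)$ and $H^n(Q)$ on $[0,1]^2\times\mathbb S^2$. Since $\partial_\tau|_{\tilde y}=T+O(\tau^{-5/2})\,y\partial_y$, we have, uniformly in $Q$,
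\[
\|f\|_{C^n(Q)}\simeq\sup_Q|f|_n,\qquad\|f\|^2_{H^n(Q)}\simeq\frac1{|Q|}\int_Q|f|_n^2 .
\]

On $[0,1]^2\times\mathbb S^2$ we use the Moser inequalities \cite[Chapter 13, Section 3]{Ta}. If $c$ is smooth with bounded derivatives and $J$ is uniformly small, then
\begin{equation}\label{moser1}
\|ff'\|_{H^n}\lesssim\|f\|_{C^0}\|f'\|_{H^n}+\|f\|_{H^n}\|f'\|_{C^0},\qquad\|c(\cdot,J)\|_{H^n}\lesssim1+\|J\|_{H^n}.
\end{equation}
Here $f$ and $f'$ are any two smooth functions. If $Z$ is a differential operator of order at most $n$ with uniformly smooth coefficients, then
\begin{equation}\label{moser2}
\|Z(ff')-fZf'\|_{L^2}\lesssim\|f\|_{C^1}\|f'\|_{H^{n-1}}+\|f\|_{H^n}\|f'\|_{C^0}.
\end{equation}

\end{document}
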